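\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{define}[thm]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\div{{\rm div\,}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\L{\mathcal{L}}
\def\eps{\varepsilon}

\title{Global admissible solutions of 3D Euler equations with\\ Kraichnan noise and $L^2$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Euler and Navier--Stokes equations with a transport noise of Kraichnan type, of H\"older exponent $\alpha<1/6$ and arbitrarily small intensity. We prove that all Leray solutions obey a fractional Sobolev bound which does not depend on the viscosity. Hence the inviscid limit is strongly compact in $L^2$, and the stochastic Euler equations have a global weak solution satisfying the energy inequality for every initial velocity of finite energy. For $\alpha<1/18$ we also obtain the local energy inequality. The main tool is the coercivity of the It\^o correction in negative Sobolev norms, used in two dimensions by Coghi--Maurelli and Jiao--Luo.
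\end{abstract}

\section{Introduction}\label{sec-intro}

This paper deals with the incompressible Euler ($\nu=0$) and Navier--Stokes ($\nu>0$) equations on $\T^3=(\R/2\pi\Z)^3$, perturbed by a Stratonovich transport noise:
\begin{equation}\label{SNS}
\left\{\aligned
&\d u+(u\cdot\nabla u-\nu\Delta u)\,\d t+\circ\d W\cdot\nabla u+\nabla \d p=0,\\
&\div u=0,\qquad u|_{t=0}=u_0 .
\endaligned\right.
\end{equation}
The Gaussian field $W$ is Brownian in time, and its spatial covariance is
\begin{equation}\label{covariance}
\E[W(1,x)\otimes W(1,y)]=\sum_{l\in\Z^3_0}q(l)\,\Pi_l\,e^{il\cdot(x-y)},\qquad \Pi_l=I_3-\frac{l\otimes l}{|l|^2},
\end{equation}
where $\Z^3_0=\Z^3\setminus\{0\}$. Throughout the paper we assume that
\begin{equation}\label{spectrum}
q(l)=q(-l)\ge0,\qquad \lim_{|l|\to\infty}|l|^{3+2\alpha}q(l)=\kappa
\end{equation}
for some $\alpha\in(0,\frac12)$ and $\kappa>0$. The standard example is the Kraichnan spectrum $q(l)=\kappa(1+|l|^2)^{-3/2-\alpha}$, see \cite{Kra}. Note that the noise may be as weak as one likes, and may vanish on any finite set of modes. Our aim is to show that, for $\alpha<\frac16$, Leray's existence theorem survives the limit $\nu\to0$.

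We realize the noise as $W=\sum_j\sigma_jB^j$ with independent Brownian motions $B^j$. The $\sigma_j$ are the vector fields $\sqrt{2q(l)}\,a\cos(l\cdot x)$ and $\sqrt{2q(l)}\,a\sin(l\cdot x)$, where one $l$ is taken from each pair $\pm l$ and $a$ runs through an orthonormal basis of $l^\perp$. In particular $\sum_j\|\sigma_j\|_{L^\infty}^2<\infty$.

\subsection{Motivations}

For $\nu>0$ and without noise, Leray \cite{Leray} constructed a global weak solution with non-increasing energy from any $u_0\in L^2$. Two basic questions arise when $\nu\to0$.
\begin{itemize}
\item[(Q1)] Are Leray solutions precompact in $L^2_{t,x}$, so that their limits solve the Euler equations?
\item[(Q2)] Does every $u_0\in L^2$ give rise to a global weak solution of the Euler equations that satisfies the energy inequality, or even the local energy inequality of Duchon and Robert \cite{DR}?
\end{itemize}
The energy bound alone allows oscillations and concentrations, and it only yields the measure-valued solutions of DiPerna and Majda \cite{DM}. A positive answer to (Q1) follows if one \emph{assumes} a Kolmogorov-type decay of the energy spectrum, uniform in $\nu$; see Chen and Glimm \cite{CG} and Drivas and Nguyen \cite{DN}. As for (Q2), convex integration gives weak solutions for all data, but their energy may jump upwards at the initial time \cite{Wie}. It gives solutions with the energy inequality for special data \cite{DLS}, which form a dense set \cite{SW}.

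To our knowledge, both questions have also remained open in the presence of noise. The general existence theorems for the stochastic 3D Euler equations \cite{BM,HZZ} produce solutions of a relaxed system, which contains a defect measure. For smooth transport noise, Hofmanov\'a, Lange and Pappalettera \cite{HLP} obtained global H\"older continuous solutions by convex integration, with initial data produced by the construction. In another direction, well-chosen noises prevent or delay the blow-up of regular solutions with high probability \cite{FL,Agr,JR}. These results do not give compactness of the inviscid limit for a fixed noise and arbitrary data.

In two dimensions, Coghi and Maurelli \cite{CM} discovered that a rough noise can supply the missing compactness. Jiao and Luo \cite{JL}, whose paper is our starting point, developed this idea for the modified SQG equations; see also \cite{BGM}. If $\theta$ is transported by Kraichnan noise, the second order terms in the It\^o expansion of $\|\theta\|^2_{\dot H^{-\lambda}}$ are bounded above by
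\begin{equation}\label{key-intro}
-c\|\theta\|_{H^{-\lambda+1-\alpha}}^2+C\|\theta\|_{\dot H^{-\lambda}}^2 .
\end{equation}
So the noise gains $1-\alpha$ derivatives, although it formally preserves the $L^2$ norm. This \emph{anomalous regularization} has since been studied for linear equations in any dimension \cite{GGM,BGrM,DGP} and for two-dimensional nonlinear models \cite{BG,GLP,LT}.

The existence proofs in \cite{CM,JL} use a negative Sobolev norm that is conserved by the nonlinearity. No such norm is available for the 3D Euler equations. Nor can the nonlinearity be absorbed by \eqref{key-intro}: given the energy bound, scaling shows that this would require a gain of $5/4$ derivatives. The obstruction is that the nonlinearity might return to large scales the energy that the noise sends to small scales.

We therefore use \eqref{key-intro} differently. Let $e_M$ be a smoothed version of the energy at frequencies above $M$. The noise increases $e_M$ at a mean rate $D_M$, which is at least of the order of $M^{-2\alpha}$ times the enstrophy below frequency $M$. The nonlinear flux is at most $CM^{3/2+\alpha}D_M^{1/2}e_M$, and is thus harmless while $e_M\le M^{-3/2-\alpha}$. To discard the other times, we apply It\^o's formula to a strongly concave function of $e_M$. This creates a new term of the wrong sign, coming from the fluctuations of $e_M$. The main observation is that \eqref{key-intro}, applied to the \emph{reciprocal} of the Fourier weight defining $e_M$, is exactly the inequality needed to control this term. We obtain a bound for $D_M$ on the set where $e_M$ is small. Finally we descend from $M=\infty$, where $e_M$ is small because $\nu>0$, losing only a small set of times at each dyadic scale.

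Several ingredients have earlier sources. Concave functions of a norm were used by Foias, Guillop\'e and Temam \cite{FGT} to estimate Leray solutions across singular times. Our flux bound is a variant of those in \cite{CET,CCFS}. The wavenumber $N$ of Section \ref{sec-descent} resembles that of Cheskidov and Shvydkoy \cite{CS}. The principle that a finite energy flux forces regularity appears in \cite{Dri,DGP}.

\subsection{Main results}

Let $H$ be the space of divergence free fields in $L^2(\T^3;\R^3)$ with zero mean, and let $\|\cdot\|$ be its norm. The corresponding Sobolev spaces $H^s$ are normed by $\|u\|_{H^s}^2=\sum_{k\in\Z^3_0}|k|^{2s}|\hat u(k)|^2$. Denote the Leray projection by $\Pi$ and set
$$A_ju=-\Pi(\sigma_j\cdot\nabla u),\qquad S=\frac12\sum_jA_j^2 .$$
The It\^o form of \eqref{SNS} is
\begin{equation}\label{Ito-form}
\d u=\big[\nu\Delta u+Su-\Pi(u\cdot\nabla u)\big]\,\d t+\sum_jA_ju\,\d B^j .
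\end{equation}
The operators $A_j$ are antisymmetric. Hence $2\<Su,u\>+\sum_j\|A_ju\|^2=0$ for $u\in H^1$, and $S$ contributes no dissipation to the energy balance.

\begin{define}\label{def-sol}
Let $\nu\ge0$ and $u_0\in H$. An admissible solution of \eqref{Ito-form} consists of a filtered probability space satisfying the usual conditions, independent Brownian motions $(B^j)_j$ for its filtration, and an adapted process $(u_t)_{t\ge0}$ with weakly continuous paths in $H$, such that:
\begin{itemize}
\item[(i)] for every smooth $\varphi\in H$, $\P$-a.s. for all $t\ge0$,
\begin{equation}\label{weak-form}
\aligned
\<u_t,\varphi\>=\<u_0,\varphi\>&+\int_0^t\big[\<u_r,u_r\cdot\nabla\varphi\>+\<u_r,\nu\Delta\varphi+S\varphi\>\big]\,\d r\\
&-\sum_j\int_0^t\<u_r,A_j\varphi\>\,\d B^j_r;
\endaligned
\end{equation}
\item[(ii)] $\P$-a.s., for $s=0$ and for almost every $s>0$,
\begin{equation}\label{energy-ineq}
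\|u_t\|^2+2\nu\int_s^t\|\nabla u_r\|^2\,\d r\le\|u_s\|^2\qquad\text{for all }t\ge s,
\end{equation}
the integral being omitted if $\nu=0$.
\end{itemize}
\end{define}

For $\nu>0$ these are the Leray solutions with the strong energy inequality. For $\nu=0$, we stress that \eqref{weak-form} contains no defect measure. Our first theorem is an estimate that is uniform in the viscosity.

\begin{thm}\label{uniform}
Let $\alpha\in(0,\frac16)$ and $s_\alpha=\frac{1-6\alpha}{1-2\alpha}$. Suppose that $0<s<1-\alpha$, $0<\theta\le1$ and $\theta s<s_\alpha$. Then every admissible solution with $\nu>0$ satisfies, for all $T>0$,
\begin{equation}\label{uniform-bound}
\E\int_0^T\|u_t\|_{H^s}^{2\theta}\,\d t\le C,
\end{equation}
where $C$ depends only on $q,s,\theta,T$ and an upper bound for $\|u_0\|$. In particular, the solutions are bounded in $L^2(\Omega\times[0,T];H^s)$ uniformly in $\nu$, for every $s<s_\alpha$.
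\end{thm}

The next theorem answers (Q1) and the first part of (Q2) for \eqref{SNS}. Put
$$\mathcal Z=C([0,\infty);H^{-1})\cap L^2_{loc}([0,\infty);H),$$
with the topology of strong convergence on bounded time intervals.

\begin{thm}\label{exist}
Let $\alpha\in(0,\frac16)$ and $u_0\in H$.
\begin{itemize}
\item[(1)] For every $\nu>0$ there is an admissible solution of \eqref{Ito-form}.
\item[(2)] Let $u^n$ be any admissible solutions with datum $u_0$ and positive viscosities $\nu_n\to0$. Then their laws are tight in $\mathcal Z$. Every limit point is the law of an admissible solution with $\nu=0$, which satisfies \eqref{uniform-bound}.
\end{itemize}
In particular, the stochastic 3D Euler equations have a global admissible solution for every $u_0\in H$.
\end{thm}

We turn to the local energy inequality. For a divergence free field $b$, let $\pi(b,u)=(-\Delta)^{-1}\div\div(b\otimes u)$ be the associated pressure. For $\phi\in C^\infty(\T^3)$ define
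$$\Gamma_\phi(b,u)=\big\<\nabla\phi,\,|u|^2b+2\pi(b,u)u\big\>,\qquad
I_\phi(u)=\sum_j\<\phi A_ju,A_ju\>+2\<\phi u,Su\>.$$
Here $\Gamma_\phi$ is the local energy flux, and $I_\phi$ is the It\^o--Stratonovich correction of the flux due to the noise. We show in Lemma \ref{I-phi} that $I_\phi$ extends continuously to $H^{1/2}$. An admissible solution is called \emph{suitable} if its paths lie in $L^3_{loc}([0,\infty);H^{1/2})$ and if, for all nonnegative $\phi\in C^\infty(\T^3)$ and $\psi\in C_c^\infty([0,\infty))$, $\P$-a.s.,
\begin{equation}\label{local}
\aligned
2\nu\int_0^\infty\!\psi\<\phi,|\nabla u|^2\>\,\d t\le{}&\psi(0)\<\phi,|u_0|^2\>+\int_0^\infty\!\<\psi'\phi+\nu\psi\Delta\phi,|u|^2\>\,\d t\\
&+\int_0^\infty\!\psi\big[\Gamma_\phi(u,u)+I_\phi(u)\big]\,\d t+\sum_j\int_0^\infty\!\psi\,\Gamma_\phi(\sigma_j,u)\,\d B^j .
\endaligned
\end{equation}
For $\nu=0$ the left-hand side is zero, and \eqref{local} is the stochastic version of the condition in \cite{DR}.

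\begin{thm}\label{suitable}
Let $\alpha\in(0,\frac1{18})$ and $u_0\in H$. Suitable solutions exist for every $\nu>0$, and their limits in Theorem \ref{exist}(2) are suitable. Consequently the stochastic 3D Euler equations have a global suitable solution for every $u_0\in H$.
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(a)] The noise is fixed: it depends neither on $\nu$ nor on $u_0$. There is no smallness condition on the data and no exceptional event of positive probability.
\item[(b)] Taking $\theta$ small in \eqref{uniform-bound}, we see that the Euler solutions belong to $H^s$ for all $s<1-\alpha$ at almost every time. The exponent $1-\alpha$ is the one known to be sharp for passive scalars \cite{DGP}.
\item[(c)] The condition $\alpha<\frac16$ means $1-\alpha>\frac56$, and $H^{5/6}$ is the critical Sobolev space for the nonlinear energy flux \cite{CCFS}. The condition $\alpha<\frac1{18}$ means $s_\alpha>\frac34$, which gives compactness in $L^3_{t,x}$.
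\item[(d)] Our solutions are weak in the probabilistic sense, and we make no claim of uniqueness. The constants degenerate as $\kappa\to0$, so the deterministic questions (Q1) and (Q2) are not settled here. Neither is the case $\alpha\ge\frac16$.
\end{itemize}
\end{rmk}

Section \ref{sec-prelim} describes the noise in Fourier variables, states our version of \eqref{key-intro} and introduces a regularized model. Section \ref{sec-a-priori} contains the new estimates and the proof of Theorem \ref{uniform}. Theorems \ref{exist} and \ref{suitable} are proved in Sections \ref{sec-exist} and \ref{sec-local}. The version of \eqref{key-intro} is proved in the appendix.

\section{Preliminaries}\label{sec-prelim}

The torus carries its normalized Lebesgue measure, and $\<\cdot,\cdot\>$ is the $L^2$ product or the duality that extends it. Sums over frequencies run over $\Z^3_0$. For a bounded even function $m:\Z^3_0\to\R$, we write $T_m$ for the Fourier multiplier with symbol $m$, and $P_R$ for the projection onto the frequencies $|k|\le R$. The letters $c,C$ denote positive constants which may depend on $q$. In Section \ref{sec-a-priori} they never depend on $\nu$ or on the scale $M$.

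\subsection{The noise in Fourier variables}

The choice of the $\sigma_j$ gives
\begin{equation}\label{orthogonal}
\sum_j\hat\sigma_j(l)\otimes\overline{\hat\sigma_j(l')}={\bf 1}_{\{l=l'\}}\,q(l)\,\Pi_l,
\end{equation}
and we have $\widehat{A_ju}(k')=-i\sum_k(\hat\sigma_j(k'-k)\cdot k)\,\Pi_{k'}\hat u(k)$. Define the rates
$$r(k,k')=q(k'-k)\,|\Pi_{k'-k}k|^2=q(k'-k)\frac{|k\times k'|^2}{|k'-k|^2}\quad(k'\ne k),\qquad r(k,k)=0 .$$
They satisfy $\sum_{k'}r(k,k')\le C|k|^2$. Expanding the square and using \eqref{orthogonal}, we find, for $u\in H^1$ and any bounded real array $\mu$,
\begin{equation}\label{square}
\sum_{j,k'}\Big|\sum_k\mu(k,k')\,(\hat\sigma_j(k'-k)\cdot k)\,\Pi_{k'}\hat u(k)\Big|^2=\sum_{k,k'}\mu(k,k')^2\,r(k,k')\,|\Pi_{k'}\hat u(k)|^2 .
\end{equation}
The same relation shows that $S$ is a symmetric Fourier multiplier of order two:
$$\widehat{Su}(k)=-\frac12\sum_{k'}r(k,k')\,\Pi_k\Pi_{k'}\hat u(k).$$
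For $a\in\mathbb C^3$ with $a\cdot k=0$, let
$$\L m(k,a)=\sum_{k'}r(k,k')\,|\Pi_{k'}a|^2\,\big(m(k')-m(k)\big).$$
Then the second order terms in the It\^o expansion of $\<T_mu,u\>$ are
\begin{equation}\label{generator}
\sum_j\<T_mA_ju,A_ju\>+2\<T_mu,Su\>=\sum_k\L m(k,\hat u(k)),\qquad u\in H^1.
\end{equation}

The following lemma is the form that \eqref{key-intro} takes for divergence free fields on $\T^3$. Its proof is given in Appendix \ref{sec-appendix}.

\begin{lem}\label{coercive}
Let $0<\lambda<\frac52-\alpha$ and $m_\lambda(k)=|k|^{-2\lambda}$. There are $c,C>0$ such that
$$\L m_\lambda(k,a)\le\big(-c|k|^{2-2\alpha}+C\big)\,m_\lambda(k)\,|a|^2$$
for all $k\in\Z^3_0$ and all $a\in\mathbb C^3$ with $a\cdot k=0$.
\end{lem}

We shall use it with $\lambda=1$ and $\lambda=2$.

\subsection{Regularized model}

For $\nu>0$ and $n\ge1$, consider Leray's regularization
\begin{equation}\label{reg}
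\d u=\big[\nu\Delta u+Su-\Pi(P_nu\cdot\nabla u)\big]\,\d t+\sum_jA_ju\,\d B^j,\qquad u|_{t=0}=u_0 .
\end{equation}

\begin{lem}\label{reg-sol}
For every $u_0\in H$, equation \eqref{reg} has an adapted solution with paths in $C([0,\infty);H)\cap L^2_{loc}([0,\infty);H^1)$. It satisfies \eqref{energy-ineq} with equality for all $0\le s\le t$.
\end{lem}

\begin{proof}
Let $\rho$ be the radial retraction of $H$ onto the ball of radius $\|u_0\|$. Replace the nonlinear term by $\Pi(P_n\rho(u)\cdot\nabla\rho(u))$. This map is globally Lipschitz from $H$ to $H^{-1}$, and it is orthogonal to $u$ when $u\in H^1$. Moreover,
$$2\<\nu\Delta v+Sv,v\>+\sum_j\|A_jv\|^2=-2\nu\|\nabla v\|^2,\qquad v\in H^1 .$$
So the modified equation is weakly monotone and coercive, with linear growth, in the triple $H^1\subset H\subset H^{-1}$. The variational existence theorem and It\^o formula \cite[Theorems 4.2.4 and 4.2.5]{PR} provide a solution. It satisfies the energy equality, since $\<u,A_ju\>=0$. Thus $\rho(u_t)=u_t$ for all $t$.
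\end{proof}

\section{A priori estimates uniform in the viscosity}\label{sec-a-priori}

For $M\ge1$ we introduce the weights
$$w(k)=\max\Big\{\frac{|k|^2}{M^2},\frac{|k|^4}{M^4}\Big\},\qquad f=\frac{w}{1+w},\qquad h=1-f=\frac1{1+w},$$
and write $f_M$ when the scale has to be shown. The energy above the scale $M$ and its rate of production are measured by
\begin{align*}
e_M(u)&=\sum_kf(k)|\hat u(k)|^2,\\
D_M(u)&=M^{-2\alpha}\sum_{|k|\le M}|k|^2|\hat u(k)|^2+M^4\sum_{|k|>M}|k|^{-2-2\alpha}|\hat u(k)|^2 .
\end{align*}
We also fix the threshold
$$\delta_M=M^{-3/2-\alpha}.$$
The reason for this choice of $f$ is that
\begin{equation}\label{reciprocal}
g:=\frac1f-1=\min\{M^2m_1,\,M^4m_2\}
\end{equation}
is a minimum of weights covered by Lemma \ref{coercive}.

\subsection{The noise and the nonlinear flux}

For $u\in H^1$ put
\begin{align*}
J_M(u)&=\sum_k\L f(k,\hat u(k)),\\
V_M(u)&=\sum_{k,k'}r(k,k')\,|\Pi_{k'}\hat u(k)|^2\,\frac{(f(k')-f(k))^2}{f(k')}.
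\end{align*}
Both series converge absolutely, because $f$ and $1/f$ are bounded on $\Z^3_0$. The quantity $J_M$ is the drift of $e_M$ due to the noise. The next lemma shows that $V_M$ controls the fluctuations of $e_M$ and that, up to a lower order term, $J_M$ dominates $V_M$ with constant one.

\begin{lem}\label{noise}
For all $u\in H^1$, $M\ge1$ and $p\in(1,2)$,
\begin{align}
&\sum_j\big(2\<T_fu,A_ju\>\big)^2\le e_M(u)\,V_M(u),\label{variance}\\
&J_M(u)-\frac p2\,V_M(u)\ge c\,(2-p)\,D_M(u)-Ce_M(u).\label{drift}
\end{align}
\end{lem}

\begin{proof}
Since $A_j$ is antisymmetric,
$$2\<T_fu,A_ju\>=\<u,[T_f,A_j]u\>=\big\<T_f^{1/2}u,\,T_f^{-1/2}[T_f,A_j]u\big\>.$$
Hence \eqref{variance} follows from the Cauchy--Schwarz inequality and from \eqref{square} with $\mu(k,k')=(f(k')-f(k))/\sqrt{f(k')}$.

To prove \eqref{drift}, we start from the identity
$$\frac{(f(k')-f(k))^2}{f(k')}=\big(f(k')-f(k)\big)+f(k)^2\big(g(k')-g(k)\big),$$
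which gives
\begin{equation}\label{identity}
J_M(u)-V_M(u)=-\sum_kf(k)^2\,\L g(k,\hat u(k)).
\end{equation}
Fix $k$, and choose $\lambda\in\{1,2\}$ with $g(k)=M^{2\lambda}m_\lambda(k)$. By \eqref{reciprocal} we have $g\le M^{2\lambda}m_\lambda$ everywhere. As the rates are nonnegative, Lemma \ref{coercive} yields
$$\L g(k,a)\le M^{2\lambda}\L m_\lambda(k,a)\le\big(-c|k|^{2-2\alpha}+C\big)\,g(k)|a|^2 .$$
Now $f^2g=fh\le f$, and $fh\ge\frac14M^4|k|^{-4}$ for $|k|>M$. Therefore \eqref{identity} implies
\begin{equation}\label{high}
J_M(u)-V_M(u)\ge cM^4\sum_{|k|>M}|k|^{-2-2\alpha}|\hat u(k)|^2-Ce_M(u).
\end{equation}

The low frequencies are controlled by $V_M$ itself. By \eqref{spectrum} there is $\Lambda\ge1$ such that $q(l)\ge\frac\kappa2|l|^{-3-2\alpha}$ for $|l|\ge\Lambda$. Let $|k|\le M$, let $a\perp k$ be a real unit vector, and put $n=\frac k{|k|}\times a$. The ball with center $6\Lambda Mn$ and radius $\Lambda M$ contains at least $cM^3$ lattice points $k'$. Each of them satisfies
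$$4\Lambda M\le|k'-k|\le8\Lambda M,\qquad|k\times k'|\ge5\Lambda M|k|,\qquad|\Pi_{k'}a|^2\ge\tfrac{24}{25},$$
as well as $f(k')\ge\frac34$, while $f(k)\le\frac12$. So each contributes at least $cM^{-3-2\alpha}|k|^2$ to the sum over $k'$ in $V_M$. Applying this to the real and imaginary parts of $\hat u(k)$, we obtain
\begin{equation}\label{low}
V_M(u)\ge cM^{-2\alpha}\sum_{|k|\le M}|k|^2|\hat u(k)|^2 .
\end{equation}
Adding $1-\frac p2$ times \eqref{low} to \eqref{high} proves \eqref{drift}.
\end{proof}

\begin{lem}\label{flux}
For all $u\in H^1$ and $M\ge1$,
$$|\<T_hu,u\cdot\nabla u\>|\le C\,D_M(u)^{1/2}\,\frac{e_M(u)}{\delta_M}.$$
\end{lem}

\begin{proof}
If $k_1+k_2+k_3=0$, then $\hat u(k_1)\cdot k_2=-\hat u(k_1)\cdot k_3$. Symmetrizing in $k_2$ and $k_3$, we get
$$\<T_hu,u\cdot\nabla u\>=\frac i2\sum_{k_1+k_2+k_3=0}\big(h(k_3)-h(k_2)\big)\,(\hat u(k_1)\cdot k_2)\,(\hat u(k_2)\cdot\hat u(k_3)).$$
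The summand is symmetric in $k_2,k_3$, so it suffices to treat $|k_2|\le|k_3|$. Its modulus is then at most $\mu\,|\hat u(k_1)||\hat u(k_2)||\hat u(k_3)|$, where
\begin{align*}
\mu=|k_2|\big(h(k_2)-h(k_3)\big)&=|k_2|\,h(k_2)f(k_3)\Big(1-\frac{w(k_2)}{w(k_3)}\Big)\\
&\le|k_2|\,h(k_2)f(k_3)\min\Big\{1,\frac{4|k_1|}{|k_3|}\Big\}.
\end{align*}
In the last step we used $w(k_2)/w(k_3)\ge(|k_2|/|k_3|)^4$ and $|k_3|-|k_2|\le|k_1|$. Note also that $f(k')\le16f(k)$ whenever $|k'|\le2|k|$.

If $|k_2|\le|k_1|$, then $|k_3|\le2|k_1|$ and
$$\mu\le4|k_2|h(k_2)\sqrt{f(k_1)f(k_3)}.$$
If $|k_1|<|k_2|$, then $|k_3|\le2|k_2|$ and $h(k_2)\le h(k_1)$, so
$$\mu\le16|k_1|h(k_1)\sqrt{f(k_2)f(k_3)}.$$
In each case we apply the Cauchy--Schwarz inequality to the two frequencies under the square root. This gives
$$|\<T_hu,u\cdot\nabla u\>|\le Ce_M(u)\sum_k|k|\,h(k)\,|\hat u(k)| .$$
Finally, $h\le\min\{1,M^4|k|^{-4}\}$ and $2\alpha<1$. Hence the square of the last sum is at most
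$$D_M(u)\Big(\sum_{|k|\le M}M^{2\alpha}+M^4\sum_{|k|>M}|k|^{2\alpha-4}\Big)\le CM^{3+2\alpha}D_M(u),$$
and $M^{3+2\alpha}=\delta_M^{-2}$.
\end{proof}

\subsection{A priori estimate at one scale}

In the rest of this section, $u$ is an admissible solution with $\nu>0$. By \eqref{energy-ineq}, $\|u_t\|\le\|u_0\|$ for all $t$, and $u_t\in H^1$ for almost every $(t,\omega)$. The latter fact will only be used qualitatively.

\begin{prop}\label{one-scale}
For $\eps\in(0,1)$ and $T>0$ there is a constant $C$, depending only on $q,\eps,T$ and an upper bound for $\|u_0\|$, such that
$$\E\int_0^T{\bf 1}_{\{e_M(u_t)\le\delta_M\}}\,D_M(u_t)\,\d t\le CM^\eps\qquad\text{for all }M\ge1 .$$
\end{prop}

\begin{proof}
We first realize $e_M(u_t)$ as a semimartingale. By \eqref{energy-ineq}, the function $t\mapsto\|u_t\|^2$ is a.s. non-increasing on a set of full measure. Its right-continuous version
$$\mathcal E_t=\lim_{\eta\downarrow0}\frac1\eta\int_t^{t+\eta}\|u_r\|^2\,\d r$$
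is adapted and non-increasing. We have $\mathcal E_0\le\|u_0\|^2$, and $\mathcal E_t=\|u_t\|^2$ for almost every $t$. Weak continuity gives $\mathcal E_t\ge\|u_t\|^2$ for every $t$. Set
$$Y_t=-\<T_hu_t,u_t\>,\qquad X_t=\mathcal E_t+Y_t .$$
Then $0\le X_t\le\mathcal E_t$ for all $t$, and $X_t=e_M(u_t)$ for almost every $(t,\omega)$.

Apply It\^o's formula to each $|\hat u_t(k)|^2$, multiply by $h(k)$ and sum over $k$. The summation is justified by dominated convergence, since $h(k)\le M^4|k|^{-4}$, $\|u_t\|\le\|u_0\|$ and $|\widehat{u\cdot\nabla u}(k)|\le|k|\|u\|^2$. Using \eqref{generator} and $\L h=-\L f$, we see that $Y$ is a continuous semimartingale with
\begin{equation}\label{dY}
\d Y=\big[J_M(u)+2\<T_hu,u\cdot\nabla u\>+2\nu\|T_h^{1/2}\nabla u\|^2\big]\,\d t+\d Z,
\end{equation}
where $\d Z=-2\sum_j\<T_hu,A_ju\>\,\d B^j$. The martingale $Z$ is square integrable on $[0,T]$. For $u\in H^1$ we have $-\<T_hu,A_ju\>=\<T_fu,A_ju\>$, so \eqref{variance} gives
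\begin{equation}\label{dZ}
\d\<Z\>_t\le X_t\,V_M(u_t)\,\d t .
\end{equation}

Let $p=2-\eps/2$, and define $\Psi$ on $[0,\infty)$ by
$$\Psi(0)=0,\qquad\Psi'(x)=(1+x/\delta_M)^{-p}.$$
Then $0<\Psi'\le1$, $0\le\Psi(x)\le x$ and $x\Psi''(x)\ge-p\Psi'(x)$. It\^o's formula for the semimartingale $X$ reads
\begin{align*}
\Psi(X_T)-\Psi(X_0)={}&\int_0^T\Psi'(X_{t-})\,\d Y_t+\frac12\int_0^T\Psi''(X_t)\,\d\<Z\>_t\\
&+\int_0^T\Psi'(X_t)\,\d\mathcal E^c_t+\sum_{0<t\le T}\big(\Psi(X_t)-\Psi(X_{t-})\big),
\end{align*}
where $\mathcal E^c$ is the continuous part of $\mathcal E$. Since $0<\Psi'\le1$, the second line is at least $\mathcal E_T-\mathcal E_0$. The left-hand side is at most $\mathcal E_T$. We insert \eqref{dY} and \eqref{dZ}, drop the nonnegative viscous term and take expectations. All terms are integrable, because $2\nu\int_0^T\|\nabla u\|^2\,\d t\le\|u_0\|^2$. The result is
\begin{equation}\label{concave}
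\E\int_0^T\Psi'(X_t)\Big[J_M(u_t)-\frac p2V_M(u_t)-2|\<T_hu_t,u_t\cdot\nabla u_t\>|\Big]\,\d t\le\|u_0\|^2 .
\end{equation}

By Lemmas \ref{noise} and \ref{flux} and Young's inequality, the bracket in \eqref{concave} is at least
$$c_\eps D_M(u_t)-CX_t-C_\eps(X_t/\delta_M)^2 .$$
Furthermore $\Psi'(X_t)X_t\le\|u_0\|^2$, and since $\delta_M^{-1}\le M^2$,
$$\Psi'(X_t)(X_t/\delta_M)^2\le(X_t/\delta_M)^{2-p}\le\|u_0\|^{\eps}M^\eps .$$
Thus $\E\int_0^T\Psi'(X_t)D_M(u_t)\,\d t\le CM^\eps$. It remains to note that $\Psi'\ge\frac14$ on $[0,\delta_M]$.
\end{proof}

\subsection{Descent through the scales}\label{sec-descent}

\begin{proof}[Proof of Theorem \ref{uniform}]
Here $M$ runs through the dyadic numbers $1,2,4,\dots$, and $\mathbf m=\d t\otimes\P$ on $[0,T]\times\Omega$. Since $f_M(k)\le|k|^2/M^2$, we have $e_M(u_t)\le M^{-2}\|\nabla u_t\|^2$. As $\frac32+\alpha<2$, the wavenumber
$$N=N(t,\omega)=\min\big\{M:\ e_{M'}(u_t)\le\delta_{M'}\text{ for all dyadic }M'\ge M\big\}$$
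is finite $\mathbf m$-almost everywhere.

We first estimate its distribution. Let $M\ge2$. For $|k|>M$ we have $f_{M/2}(k)\le1\le2f_M(k)$, and for $|k|\le M$ we have $f_{M/2}(k)\le16|k|^2/M^2$. Consequently,
$$e_{M/2}(u)\le2e_M(u)+16M^{2\alpha-2}D_M(u).$$
On the set $\{N=M\}$, we know that $e_M(u_t)\le\delta_M$ and $e_{M/2}(u_t)>\delta_{M/2}\ge2^{3/2}\delta_M$. Hence, on this set,
$$D_M(u_t)\ge\frac{2^{3/2}-2}{16}\,M^{2-2\alpha}\delta_M\ge\frac1{20}M^{1/2-3\alpha}.$$
Proposition \ref{one-scale} and Chebyshev's inequality give $\mathbf m(N=M)\le CM^{\eps-1/2+3\alpha}$ for every $\eps\in(0,1)$. Summing over $M$, we obtain a bound independent of $\nu$:
\begin{equation}\label{N-moment}
\E\int_0^TN^\gamma\,\d t\le C_\gamma\qquad\text{for }0<\gamma<\tfrac12-3\alpha .
\end{equation}

Now we split $u_t$ at the frequency $N$. For $|k|\le N$ we have $f_N(k)\ge|k|^2/(2N^2)$, so
$$\|\nabla P_Nu_t\|^2\le2N^2e_N(u_t)\le2N^{1/2-\alpha}.$$
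Interpolation with the energy bound gives
$$\|P_Nu_t\|_{H^s}^{2\theta}\le CN^{\theta s(1/2-\alpha)}.$$
The assumption $\theta s<s_\alpha$ says precisely that this exponent is less than $\frac12-3\alpha$. So \eqref{N-moment} bounds the contribution of the low frequencies.

For the high frequencies we sum over the shells $M/2<|k|\le M$ with $M>N$. At all these scales $e_M(u_t)\le\delta_M$, and therefore
$$\|u_t-P_Nu_t\|_{H^s}^2\le4\sum_MM^{2s-2+2\alpha}\,{\bf 1}_{\{e_M(u_t)\le\delta_M\}}\,D_M(u_t).$$
By Proposition \ref{one-scale} with $\eps<\min\{1,2(1-\alpha-s)\}$, the integral of the right-hand side with respect to $\mathbf m$ is bounded independently of $\nu$. Since $x^\theta\le1+x$ for $x\ge0$, this proves \eqref{uniform-bound}. For the last assertion, take $\theta=1$ and note that $s_\alpha<1-\alpha$.
\end{proof}

\section{Weak existence}\label{sec-exist}

With Theorem \ref{uniform} at hand, Theorem \ref{exist} follows from the stochastic compactness method, as in \cite{FG,JL}. We prove its two parts together, by considering a sequence $(u^n)$ of one of the following types.
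\begin{itemize}
\item[(A)] $\nu_n=\nu>0$ is fixed, $u^n$ is the solution of \eqref{reg} given by Lemma \ref{reg-sol}, and $b^n=P_nu^n$.
\item[(B)] $0<\nu_n\to\nu=0$, $u^n$ is an admissible solution with viscosity $\nu_n$, and $b^n=u^n$.
\end{itemize}
In both cases $u^n$ satisfies \eqref{energy-ineq}, and it satisfies \eqref{weak-form} with the nonlinear term $\<u^n,b^n\cdot\nabla\varphi\>$. Moreover, for all $T>0$,
\begin{equation}\label{bounds}
\sup_{n,t}\|u^n_t\|\le\|u_0\|,\qquad\sup_n\E\int_0^T\|u^n_t\|_{H^\sigma}^2\,\d t<\infty .
\end{equation}
Here $\sigma=1$ in case (A), by the energy equality. In case (B), $\sigma$ is any number in $(0,s_\alpha)$, by Theorem \ref{uniform}.

\subsection*{Step 1: Tightness}

Integrable functions on $\T^3$ have finite Sobolev norm of order $-2$. So the drift in the equation for $u^n$ is bounded in $H^{-3}$ by $C(\|u_0\|+\|u_0\|^2)$. Also $\sum_j\|A_ju^n\|^2_{H^{-1}}\le C\|u_0\|^2$. The Burkholder--Davis--Gundy inequality yields
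$$\E\|u^n_t-u^n_s\|_{H^{-3}}^4\le C_T|t-s|^2,\qquad s,t\in[0,T].$$
By Kolmogorov's criterion, $\E\|u^n\|_{C^{1/5}([0,T];H^{-3})}$ is bounded.

A bounded subset of $L^\infty(0,T;H)\cap C^{1/5}([0,T];H^{-3})$ is relatively compact in $C([0,T];H^{-1})$, by the Arzel\`a--Ascoli theorem. If it is also bounded in $L^2(0,T;H^\sigma)$, then it is relatively compact in $L^2(0,T;H)$, by interpolation. Hence \eqref{bounds} and Chebyshev's inequality show that the laws of $(u^n)$ are tight in $\mathcal Z$.

\subsection*{Step 2: Almost sure convergence}

Take any subsequence along which these laws converge. After a further extraction, the joint laws of $u^n$ and its driving motions $B^n=(B^{n,j})_j$ converge in $\mathcal Z\times C([0,\infty))^{\mathbb N}$. By Skorohod's theorem we may assume that all the processes are defined on one probability space, and that $(u^n,B^n)\to(u,B)$ almost surely. The new pairs satisfy the same equations and inequalities, each in its own augmented natural filtration.

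The increments of $B^n$ after time $t$ are independent of $(u^n,B^n)|_{[0,t]}$, and this property passes to the limit. Thus the $B^j$ are independent Brownian motions for the augmented natural filtration of $(u,B)$. Since $u$ is continuous in $H^{-1}$ and bounded in $H$, it is weakly continuous in $H$. For the same reason $u^n_t\rightharpoonup u_t$ in $H$ for every $t$.

\subsection*{Step 3: Passage to the limit}

Almost surely, both $u^n$ and $b^n$ converge to $u$ strongly in $L^2(0,T;H)$. Therefore all the time integrals in \eqref{weak-form} converge, including the nonlinear one.

For the stochastic term we use \cite[Lemma 2.1]{DGT}. It states that if $B^n\to B$ as above, and the predictable integrands converge in probability in $L^2(0,T;\ell^2)$, then the stochastic integrals converge in probability in $L^2(0,T)$. Its hypothesis holds because
$$\sum_j|\<u^n-u,A_j\varphi\>|^2\le C\|\nabla\varphi\|^2\|u^n-u\|^2 .$$
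Hence $u$ satisfies \eqref{weak-form} for almost every $t$, and then for every $t$ by continuity.

\subsection*{Step 4: Conclusion}

Fix $\omega$ outside a null set. Along a subsequence, $\|u^n_s\|\to\|u_s\|$ for $s=0$ and for almost every $s>0$. For every $t$, we have $\|u_t\|\le\liminf_n\|u^n_t\|$. In case (A) we also have $\nabla u^n\rightharpoonup\nabla u$ in $L^2((0,T)\times\T^3)$, by the energy equality. So \eqref{energy-ineq} passes to the limit, and $u$ is an admissible solution with viscosity $\nu$.

In case (B), the bound \eqref{uniform-bound} holds for $u$ by lower semicontinuity and Fatou's lemma. Cases (A) and (B) give parts (1) and (2) of Theorem \ref{exist}, respectively. \qed

\section{Local energy inequality}\label{sec-local}

The two terms that make up $I_\phi(u)$ are each defined only for $u\in H^1$. A cancellation between them saves half a derivative.

\begin{lem}\label{I-phi}
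For $\phi\in C^\infty(\T^3)$, the quadratic form $I_\phi$ extends continuously to $H^{1/2}$.
\end{lem}

\begin{proof}
Let $u,v\in H$ be trigonometric polynomials. Since $A_ju=-\sigma_j\cdot\nabla u-\nabla\pi(\sigma_j,u)$, integration by parts gives
\begin{align*}
\beta_j(u,v):={}&\<\phi u,A_jv\>+\<\phi v,A_ju\>\\
={}&\big\<\nabla\phi,\,(u\cdot v)\sigma_j+\pi(\sigma_j,u)v+\pi(\sigma_j,v)u\big\>.
\end{align*}
Consequently,
\begin{equation}\label{beta}
|\beta_j(u,v)|\le C\|\nabla\phi\|_{L^\infty}\|\sigma_j\|_{L^\infty}\|u\|\|v\| .
\end{equation}
The symmetric bilinear form associated with $I_\phi$ is
\begin{align*}
I_\phi(u,v)&=\sum_j\<\phi A_ju,A_jv\>+\<\phi u,Sv\>+\<\phi v,Su\>\\
&=\frac12\sum_j\big[\beta_j(u,A_jv)+\beta_j(A_ju,v)\big].
\end{align*}
By \eqref{beta}, it satisfies
$$|I_\phi(u,v)|\le C\|\nabla\phi\|_{L^\infty}\big(\|u\|\|\nabla v\|+\|\nabla u\|\|v\|\big).$$
Extend it to complex $\phi,u,v$ by multilinearity, and take $\phi=e^{in\cdot x}$, $u=ae^{ik\cdot x}$ and $v=a'e^{ik'\cdot x}$. By \eqref{orthogonal}, the form vanishes unless $n+k+k'=0$. In that case it is bounded by
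$$C|n|(|k|+|k'|)|a||a'|\le C|n|^{2}|k|^{1/2}|k'|^{1/2}|a||a'| .$$
Summing over the frequencies, we obtain
$$|I_\phi(u,v)|\le C\Big(\sum_n|n|^2|\hat\phi(n)|\Big)\|u\|_{H^{1/2}}\|v\|_{H^{1/2}},$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suitable}]
Let $u^n$ be the solution of \eqref{reg} given by Lemma \ref{reg-sol}. It belongs to $L^2(0,T;H^1)$, and its drift belongs to $L^2(0,T;H^{-1})$. We may therefore apply It\^o's formula to $\psi\<\phi P_Ru^n,P_Ru^n\>$ and let $R\to\infty$. For smooth divergence free $b$ and $u\in H^1$, we have
\begin{align*}
-2\<\phi u,\Pi(b\cdot\nabla u)\>&=\Gamma_\phi(b,u),\\
2\<\phi u,\Delta u\>&=\<\Delta\phi,|u|^2\>-2\<\phi,|\nabla u|^2\>.
\end{align*}
It follows that $u^n$ satisfies \eqref{local} with equality, with $\Gamma_\phi(P_nu^n,u^n)$ in place of $\Gamma_\phi(u,u)$.

Now let $(u^n)$ be a sequence of type (A), or a sequence of type (B) consisting of suitable solutions. It is enough to show that the limit $u$ found in Section \ref{sec-exist} is suitable. In both cases $u^n$ satisfies \eqref{local} with the flux $\Gamma_\phi(b^n,u^n)$. Since $\alpha<\frac1{18}$, we have $s_\alpha>\frac34$, so \eqref{bounds} holds for some $\sigma\in(\frac34,1]$. By Fatou's lemma it also holds for $u$. With $\gamma=\frac3{4\sigma}<1$, interpolation gives
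$$\|v\|_{H^{1/2}}^3\le\|v\|^{3-2\gamma}\|v\|_{H^\sigma}^{2\gamma}.$$
We apply this to $v=u^n-u$, and use H\"older's inequality, \eqref{bounds} and the strong convergence in $L^2(0,T;H)$. This yields
$$\E\int_0^T\|u^n_t-u_t\|_{H^{1/2}}^3\,\d t\to0 .$$
Along a subsequence, both $u^n$ and $b^n$ thus converge to $u$ almost surely in $L^3(0,T;H^{1/2})$, for every $T$. By Sobolev embedding they also converge in $L^3((0,T)\times\T^3)$.

The map $(b,u)\mapsto\pi(b,u)$ is continuous from $L^3\times L^3$ to $L^{3/2}$, by the Calder\'on--Zygmund inequality. Together with Lemma \ref{I-phi}, this shows that all the time integrals on the right-hand side of \eqref{local} converge. Next, $\Gamma_\phi(\sigma_j,u)=\beta_j(u,u)$, so \eqref{beta} gives
$$\sum_j|\Gamma_\phi(\sigma_j,u^n)-\Gamma_\phi(\sigma_j,u)|^2\le C_\phi\|u_0\|^2\|u^n-u\|^2 .$$
We apply \cite[Lemma 2.1]{DGT} on an interval strictly larger than the support of $\psi$. The stochastic integrals are constant in time beyond this support, so their final values converge in probability.

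Finally, the left-hand side of \eqref{local} is weakly lower semicontinuous in case (A), and it is nonnegative in case (B). Hence $u$ satisfies \eqref{local}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{coercive}}\label{sec-appendix}

Treating real and imaginary parts separately, we may assume that $a$ is a real unit vector. Put $e=k/|k|$ and $k'=|k|y$. Then
\begin{equation}\label{Riemann}
\frac{\L m_\lambda(k,a)}{|k|^{2-2\alpha-2\lambda}}=\frac1{|k|^3}\sum_y|k|^{3+2\alpha}q\big(|k|(y-e)\big)\,\frac{|e\times y|^2}{|y-e|^2}\,|\Pi_ya|^2\big(|y|^{-2\lambda}-1\big),
\end{equation}
where $y$ runs through the lattice $|k|^{-1}\Z^3$ with its two points $0$ and $e$ removed.

By \eqref{spectrum}, $q(l)\le C|l|^{-3-2\alpha}$. So the summand is $O(|y|^{2-2\lambda})$ near $0$, $O(|y-e|^{-2-2\alpha})$ near $e$, and $O(|y|^{-3-2\alpha})$ at infinity. For small $\eta>0$, the regions $|y|\le\eta$, $|y-e|\le\eta$ and $|y|\ge1/\eta$ therefore contribute to \eqref{Riemann} at most
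$$C\big(\eta^{5-2\lambda}+\eta^{1-2\alpha}+\eta^{2\alpha}\big),$$
uniformly in $k$. On the remaining region, \eqref{spectrum} allows us to replace $|k|^{3+2\alpha}q(|k|(y-e))$ by $\kappa|y-e|^{-3-2\alpha}$ with an error tending to zero. What is left is a Riemann sum of a uniformly Lipschitz function. Thus, as $|k|\to\infty$, the expression \eqref{Riemann} converges, uniformly in $e$ and $a$, to $\kappa\mathcal I$, where
$$\mathcal I=\int_{\R^3}\Theta(y)\big(|y|^{-2\lambda}-1\big)\,\d y,\qquad\Theta(y)=\frac{|e\times y|^2\,|\Pi_ya|^2}{|y-e|^{5+2\alpha}}.$$
This integral converges absolutely. By rotation invariance, it does not depend on the orthonormal pair $(e,a)$.

We find its sign by inversion in the unit sphere, a device known in wave turbulence as the Zakharov transformation \cite{ZLF}. For $y=z/|z|^2$ we have
$$\Pi_y=\Pi_z,\qquad|e\times y|=\frac{|e\times z|}{|z|^2},\qquad|y-e|=\frac{|z-e|}{|z|},\qquad\d y=\frac{\d z}{|z|^6}.$$
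Hence $\Theta(y)\,\d y=|z|^{2\alpha-5}\Theta(z)\,\d z$. Making this substitution in the region $|y|>1$, we obtain
$$\mathcal I=\int_{|z|<1}\Theta(z)\big(|z|^{-2\lambda}-1\big)\big(1-|z|^{2\lambda+2\alpha-5}\big)\,\d z<0,$$
because $\lambda>0$ and $2\lambda+2\alpha<5$.

It follows that $\L m_\lambda(k,a)\le\frac12\kappa\mathcal I\,|k|^{2-2\alpha}m_\lambda(k)$ for all large $|k|$. For the finitely many remaining $k$, we use $\L m_\lambda(k,a)\le C|k|^2$ and enlarge the constant $C$ in the statement. \qed

\end{document}
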